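# Random walks on the torus with perfect Zariski closure and arbitrary translations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove quantitative equidistribution for linear and affine random walks on $\mathbb T^d$ whose linear part has connected perfect Zariski closure and no nontrivial bounded composition factor. Neither irreducibility nor semisimplicity is needed. The law of the translations is arbitrary, the constants depend only on the linear part, and the bounds are uniform in the frequency. We also remove the finite support hypothesis from the theorem of He, Lakrec and Lindenstrauss on strongly irreducible affine walks.

## 1. Introduction

Let $\mu$ be a Borel probability measure on $\mathrm{GL}_d(\mathbb Z)\ltimes\mathbb T^d$, $d\ge2$. Let $x_n=g_n\cdots g_1x$, where the $g_i$ are independent with law $\mu$. Write $\mu_0$ for the law of the linear part, $\Gamma\ne1$ for the group generated by $\operatorname{supp}\mu_0$, and $G$ for its Zariski closure. We always assume that $\int\|\gamma\|^\sigma d\mu_0<\infty$ for some $\sigma>0$. Put $e(\theta)=e^{2\pi i\theta}$. We ask when a Fourier coefficient $\mathbb E\,e(\langle a,x_n\rangle)$ can be large.

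### Previous results

- **Linear walks.** Bourgain, Furman, Lindenstrauss and Mozes [BFLM] proved quantitative equidistribution for strongly irreducible proximal $\Gamma$. He and de Saxcé removed proximality [HS1] and then treated all semisimple $G$ [HS2].
- **Affine walks.** Boyer [B] treated translations satisfying a Diophantine condition. He, Lakrec and Lindenstrauss [HLL1, Theorem 1.3] treated finitely supported $\mu$ with strongly irreducible $\Gamma$, under a technical assumption removed in [HLL2, §1.3]. It is remarked in [HS2] that their argument could be adapted to semisimple $G$.
- **Non-semisimple groups.** [HLL2, Theorem 1.1] lifts equidistribution from a factor when the growth rate of the walk on the fibre is less than twice a relative spectral gap. The ergodic methods of [BQ2] and [EL], the latter reaching beyond semisimple groups, give no rates.

### New results

We work under one of two hypotheses.

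**(P)** $G$ is connected and perfect, and $\Gamma$ has unbounded image in every nontrivial composition factor of $\mathbb R^d$.

**(S)** $\Gamma$ acts strongly irreducibly on $\mathbb R^d$.

Let $\lambda_*>0$ be the smallest top Lyapunov exponent of $\mu_0$ on a nontrivial composition factor of $\mathbb R^d$. Let $J\subset M_d(\mathbb Z)$ be the additive group generated by the matrices $\gamma-1$, $\gamma\in\Gamma$, and fix a basis $y_1,\dots,y_D$ of $J$. For $a\in\mathbb Z^d$ and $v\in\mathbb T^d$ put
$$|v|_a=\max_i\operatorname{dist}(\langle a,y_iv\rangle,\mathbb Z),\qquad T_{a,q}=\{v:|qv|_a=0\}.$$
Then $T_{a,q}$ is a closed $\Gamma$-invariant subgroup. It is proper unless the character $a$ is $\Gamma$-invariant. Throughout, $q$ is a positive integer.

**Theorem A (linear walks).** *Assume (P), and that $\mu=\mu_0$ is linear. For $0<\lambda<\lambda_*$ there is $C=C(\mu_0,\lambda)$ with the following property. If $x\in\mathbb T^d$, $a\in\mathbb Z^d$, $t\in(0,\frac12)$, $n\ge C\log(1/t)$ and $|\mathbb E\,e(\langle a,x_n\rangle)|\ge t$, then $|qx|_a\le e^{-\lambda n}$ for some $q\le t^{-C}$.*

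For the affine statements, put $L=\log(1/t)$ in case (P). In case (S), put $L=\log(\|a\|/t)$ and let $|v|_a$ mean the distance from $v$ to $0$.

**Theorem B (arbitrary translations).** *Assume (P) or (S). For $0<\lambda<\lambda_*$ and $\varepsilon>0$ there is $C=C(\mu_0,\lambda,\varepsilon)$ with the following property. If $x\in\mathbb T^d$, $a\ne0$, $t\in(0,\frac12)$, $n\ge CL$ and $|\mathbb E\,e(\langle a,x_n\rangle)|\ge t$, then there are $q\le e^{CL}$, $z\in\mathbb T^d$ and $j\le\varepsilon n$ such that*
$$\text{(i)}\quad\mu\{g:|q(gz-z)|_a>e^{-\lambda n}\}\le\frac{CL}{n},\qquad\text{(ii)}\quad\mathbb P\big(|x_j-z|_a\le e^{-\lambda n}\big)\ge e^{-CL}.$$

**Corollary C.** *Assume (P) or (S), and let $\mu=(\gamma,u)_*\mathbb P$ come from a finite probability space. Then, with $C$ independent of the translation part $u$, the conclusion of Theorem B can be replaced by: for some $q\le e^{CL}$, every $g\in\operatorname{supp}\mu$ satisfies $|q(gx-x)|_a\le e^{-\lambda n}$.*

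**Corollary D.** *Assume (P) or (S), and that no nontrivial character is $\Gamma$-invariant. For every $x$, either $x_n$ converges in law to Haar measure, or $\operatorname{supp}\mu$ preserves $x+T$ for some proper closed $\Gamma$-invariant subgroup $T$. Under (S), $T$ is finite.*

Case (S) of Corollary C is the theorem of [HLL1, HLL2]. There are two main advances. Case (P) allows a unipotent radical, with no numerical condition on the walk. Theorem B and Corollary D allow any law for the translations, which is new even under (S).

**Remarks.**

1. Hypothesis (P) holds whenever $G$ is connected and perfect and its semisimple quotient has no compact factor. One example is $\mathrm{SL}_2(\mathbb Z[X]/(X^2))$ acting on $\mathbb T^4$. Another is the walk by $\begin{pmatrix}A&1\\0&A'\end{pmatrix}$, with $A,A'$ independent and each generating a Zariski-dense subgroup of $\mathrm{SL}_k$. In [HLL2, §2.3] this walk is treated when $A'$ has a large enough spectral gap.

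2. The order $L/n$ in (i) is sharp. Take $x=0$, and at each step add a Haar-random translation with probability $p$, where $1/n\le p\le1/2$. Then $t=(1-p)^n$. For fixed non-invariant $a$, the left side of (i) is at least $p/2\asymp L/n$.

3. Perfectness cannot be dropped. Take $\begin{pmatrix}A&kA\\0&A\end{pmatrix}$, with $A$ generating $\mathrm{SL}_2(\mathbb Z)$ and $k$ independent and uniform in $\{-1,0,1\}$. For $a=(1,0,0,0)$ and $x=(0,0,\theta,0)$, the coefficient has mean $\gg n^{-1/2}$ over $\theta$. This is incompatible with the conclusion of Theorem A.

4. We do not treat nontrivial bounded composition factors, or disconnected $G$ outside (S). For semisimple linear walks, [HS2] covers both.

Theorem A is proved in §§3–6 by induction on the ring spanned by $\Gamma$, with [HS2] as the base case. The main step is an exact sum-product argument, Proposition 6. Theorem B then follows from an inverse theorem for the concentration of affine walks, Proposition 8.

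## 2. Tools

Write $P_m=\mu_0^{*m}$, and let $\gamma_m$ have law $P_m$. On a torus with a fixed basis, $|v|$ is the sup-distance to $0$ and $\operatorname{vol}$ is the Haar probability measure. Implied constants depend only on $\mu_0$ unless indicated. The meaning of "large" may depend on all fixed parameters. We use four known results.

**(T1)** [HS2, Theorem 1.1, special case]. Suppose that $G$ is semisimple, that every simple submodule of $\mathbb R^d$ has top exponent greater than $\lambda>0$, and that the $G^\circ$-orbit of $a\in\mathbb Z^d$ spans the dual of $\mathbb R^d$. There is $C=C(\mu_0,\lambda)$ such that if $t\in(0,\frac12)$, $n\ge C\log(\|a\|/t)$ and $|\mathbb E\,e(\langle a,\gamma_nx\rangle)|\ge t$, then $x$ is within $e^{-\lambda n}$ of a torsion point of order at most $(\|a\|/t)^C$.

**(T2)** [F, FK]. A strongly irreducible, unbounded, unimodular walk has positive top exponent. The top exponent of a representation is the largest top exponent of its composition factors. If every nonzero invariant subspace has top exponent at least $\beta$, then $\iint\log(\|\gamma v\|/\|v\|)\,d\mu_0\,d\nu\ge\beta$ for every stationary measure $\nu$ on projective space.

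**(T3)** [N; SGV, Theorem 1 and §3]. Let a finite symmetric set generate $\Gamma'\subset\mathrm{GL}_d(\mathbb Z)$, with connected perfect Zariski closure $G$. For large primes $p$, the group $\Gamma'\bmod p$ contains the subgroup $G(\mathbb F_p)^+$ generated by the elements of order $p$. This subgroup is normal and of bounded index in $G(\mathbb F_p)$. The Cayley graphs of the groups $\Gamma'\bmod p$ are expanders.

**(T4)** Balog–Szemerédi–Gowers [T, Theorems 4.6 and 5.2]. Let $S$ be a nonempty open subset of a torus with $\|1_S*1_{-S}\|_2^2\ge\operatorname{vol}(S)^3/K_0$, where $K_0\ge2$. There are $K=K_0^{O(1)}$ and a symmetric open set $H$ such that $K$ translates of $H$ cover $H+H$, $\operatorname{vol}H\le K\operatorname{vol}S$, and some translate of $H$ contains a proportion $1/K$ of $S$.

The use of expansion modulo primes in the next lemma follows [HS1].

**Lemma 1.** *Let $G$ be connected and perfect. There is $c_0>0$ such that the following hold for large $m$.*

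*(a) $P_m(\Lambda)\le e^{-2c_0m}$ for every proper affine subspace $\Lambda$ of $1+J_{\mathbb Q}$.*

*(b) Every $E\subset\Gamma$ with $P_m(E)\ge e^{-c_0m}$ contains $h_0,\dots,h_D$ of norm $e^{O(m)}$ such that the $h_i-h_0$ form a basis of $J_{\mathbb Q}$.*

*(c) Suppose that $\Gamma$ fixes no nonzero vector of $\mathbb R^d$. If $v,w\in\mathbb T^d$ and $\mathbb P(|\gamma_mv-w|\le r)\ge e^{-c_0m}$, then $|qv|\le e^{O(m)}r$ for some $q\le e^{O(m)}$.*

*Proof.* For finite $\Sigma\subset\operatorname{supp}\mu_0$ and $k\ge1$, let $H(\Sigma,k)$ be the Zariski closure of the group generated by $\Sigma^{-k}\Sigma^k$. These $\mathbb Q$-groups increase with $\Sigma$ and $k$, and
$$s^{-1}H(\Sigma,k)s\subset H(\Sigma\cup\{s\},k+1)\qquad(s\in\operatorname{supp}\mu_0).$$
So their identity components stabilise at a normal subgroup $H^\circ$ of $G$. The quotients $H(\Sigma,k)/H^\circ$ are then finite subgroups of $(G/H^\circ)(\mathbb Q)$, so they have bounded order by Minkowski's theorem. Hence $H(\Sigma,k)$ stabilises at a normal subgroup $H$. All elements of $\operatorname{supp}\mu_0$ agree modulo $H$, so $G/H$ is abelian and $H=G$. Fix $\Sigma,k$ with $H(\Sigma,k)=G$.

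Let $p$ be a large prime. In $\ell^2(G(\mathbb F_p))$, the orthogonal complement of the $G(\mathbb F_p)^+$-invariant functions is $\Gamma$-invariant. By (T3), each unit vector in it is moved a definite distance by some element of $\Sigma^{-k}\Sigma^k$. Thus convolution by $P_k$ has norm bounded away from $1$ there, uniformly in $p$. It follows that $\gamma_m\bmod p$ takes each value with probability $O(1/\#G(\mathbb F_p)+e^{-cm})$.

We may assume that $\Lambda=\{1+y:\ell(y)=b\}$, with $\ell:J\to\mathbb Z$ onto and $b\in\mathbb Z$. For $p$ large independently of $\ell$, the reduction of $\ell$ extends to a linear form on $M_d(\mathbb F_p)$. This form is nonconstant on $\Gamma\bmod p$, since the $\gamma-1$ generate $J$. Also $G\bmod p$ is absolutely irreducible. By the Lang–Weil estimates, $\ell(\gamma-1)=b$ holds on a proportion $O(1/p)$ of $G(\mathbb F_p)$. Hence $P_m(\Lambda)=O(1/p+p^{d^2}e^{-cm})$. Taking $p\asymp e^{cm/(2d^2)}$ proves (a).

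For (b), Markov's inequality gives $\mathbb P(\|\gamma_m\|>e^{Cm})\le e^{-2c_0m}$ for a suitable $C$. Remove these elements from $E$ and apply (a).

For (c), part (b) gives $|(h_i-h_0)v|\le2r$. The matrices $h_i-h_0$ have no common kernel, so $d$ of their rows form a nonsingular integer matrix with entries $e^{O(m)}$. Multiply by its adjugate. ∎

**Lemma 2.** *Let $\chi$ be a random character of an abelian group and let $\phi(u)=|\mathbb E\chi(u)|$.*

*(a) If $u,u'$ are independent with the same law, then $\mathbb E\phi(u-u')\ge(\mathbb E\phi(u))^2$.*

*(b) Among more than $2/t^2$ points of $\{\phi\ge t\}$, two distinct ones satisfy $\phi(u-u')\ge t^2/2$.*

*Proof.* Write $\phi(u)=c(u)\mathbb E_\chi\chi(u)$ with $|c(u)|=1$. Then
$$(\mathbb E\phi(u))^2\le\mathbb E_\chi|\mathbb E_uc(u)\chi(u)|^2\le\mathbb E\phi(u-u').$$
For (b), take $u$ uniform among the given points. ∎

## 3. The ring of the walk

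In §§3–6 we assume (P). Let $R\subset M_d(\mathbb Z)$ be the ring spanned by $\Gamma$. Then $J$ is a two-sided ideal of $R$. The map $\gamma\mapsto\gamma-1$ is an algebraic homomorphism from $G$ to the vector group $J_{\mathbb C}/J_{\mathbb C}^2$. Since $G$ is perfect, $J_{\mathbb Q}^2=J_{\mathbb Q}$.

Let $X=\operatorname{Hom}(J,\mathbb T)$, a torus with Lie algebra $V=\operatorname{Hom}(J,\mathbb R)$. Both are left $R$-modules, by $(b\xi)(y)=\xi(yb)$. Since $J_{\mathbb Q}^2=J_{\mathbb Q}$, no nonzero vector of $V$ is $\Gamma$-fixed. So Lemma 1(c) applies to the action on $X$, after decreasing $c_0$. Define
$$F_n(\xi)=|\mathbb E\,e(\xi(\gamma_n-1))|.$$
The identity $\gamma h-1=(\gamma-1)h+(h-1)$ gives
$$F_n(\xi)\le\mathbb E\,F_{n-k}(\gamma_k\xi)\qquad(0\le k\le n).\tag{1}$$

Let $N$ be the radical of $R_{\mathbb Q}$. It lies in $J_{\mathbb Q}$, because $R_{\mathbb Q}/J_{\mathbb Q}$ is $0$ or $\mathbb Q$. Choose a Wedderburn decomposition $\mathcal A:=R_{\mathbb R}=\mathcal S\oplus N_{\mathbb R}$ with $\mathcal S$ semisimple. The simple factors of $\mathcal S$ correspond to the isomorphism classes of composition factors of $\mathbb R^d$. By (P) and (T2), the nontrivial ones have positive top exponent. The letter $\beta$ will range over these positive exponents.

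Let $\iota_\beta$ be the sum of the identity elements of the factors with exponent at least $\beta$, and put $\mathcal A_\beta=\mathcal A\iota_\beta\mathcal A$. Then
$$\mathcal A_\beta=\mathcal S\iota_\beta\oplus(\mathcal A_\beta N_{\mathbb R}+N_{\mathbb R}\mathcal A_\beta),\qquad\mathcal A_{\lambda_*}=J_{\mathbb R}.\tag{2}$$
The first identity follows by expanding $\mathcal A\iota_\beta\mathcal A$. For the second, $\iota_{\lambda_*}$ kills the trivial module $\mathcal A/J_{\mathbb R}$, so $\mathcal A_{\lambda_*}\subset J_{\mathbb R}$. The image of $J_{\mathbb R}$ in $\mathcal A/\mathcal A_{\lambda_*}$ kills every simple module, so it is nilpotent. It equals its square, so it is zero.

Choose a basis $f_1,\dots,f_D$ of $J_{\mathbb R}$ and exponents $\beta_i$ with $\mathcal A_\beta=\operatorname{span}\{f_i:\beta_i\ge\beta\}$. Put
$$\kappa=\sum\beta_i,\qquad B_n=\Big\{\sum z_if_i:|z_i|\le e^{\beta_in}\Big\},\qquad U_n=\{v\in V:|v(f_i)|\le e^{-\beta_in}\}.$$
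We also write $U_n$ for its image in $X$. For $M\ge1$, the box $MB_n$ contains $O(M^De^{\kappa n})$ points of $J$. The box $B_n$ contains a ball of radius $\gg e^{\lambda_*n}$ about $0$.

Using sup-norms in this basis, let $[v]=\max_\beta\|v|_{\mathcal A_\beta}\|^{1/\beta}$, so that $U_n=\{[v]\le e^{-n}\}$. For $\xi\in X$, let $[\xi]$ be the minimum of $[v]$ over lifts $v$ of $\xi$. Since the $\mathcal A_\beta$ are ideals, $bU_n\subset O(\|b\|)U_n$ for $b\in R$.

**Lemma 3.** *Let $0<\varepsilon<1$. There are $c,\alpha,C>0$ such that:*

*(a) $\mathbb P(\gamma_n-1\notin e^{\varepsilon n}B_n)\le e^{-cn}$ for large $n$;*

*(b) $\mathbb E\big([\gamma_n\xi]^{-\alpha}\big)\le Ce^{-\alpha(1-\varepsilon)n}[\xi]^{-\alpha}+C$ for all $n$ and all $\xi\ne0$.*

*Proof.* (a) The $i$-th coordinate of $\gamma_n-1$ depends only on its image in $\mathcal A/\sum_{\beta>\beta_i}\mathcal A_\beta$. By (T2), this left module has top exponent at most $\beta_i$. Bound the operator norm by the product of the norms of blocks of a fixed large length, and apply Cramér's inequality.

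(b) This is the drift argument of [EM]. No nonzero submodule of $\mathcal A_\beta^*$ is killed by $\iota_\beta$, because $\mathcal A_\beta\iota_\beta\mathcal A=\mathcal A_\beta$. So each has top exponent at least $\beta$. Limits of Cesàro averages on projective space are stationary. Hence (T2) gives a large $\ell$ with
$$\mathbb E\log(\|\gamma_\ell v\|/\|v\|)\ge(1-\varepsilon/2)\beta\ell$$
for all $\beta$ and all nonzero $v\in\mathcal A_\beta^*$. For $v\in V\setminus\{0\}$, apply this with a $\beta$ attaining the maximum in $[v]$. A second-order expansion in $\alpha$ gives, for small $\alpha$,
$$\mathbb E\big([\gamma_\ell v]^{-\alpha}\big)\le e^{-\alpha(1-\varepsilon)\ell}[v]^{-\alpha}.$$

Each $\gamma$ distorts $[\cdot]$ by a factor at most $M(\gamma)=O(\|\gamma\|^{O(1)})$. Fix $r_0>0$ such that every vector with $[v]\le r_0$ is a minimal lift. Let $v$ be a minimal lift of $\xi$. Either $[\gamma v]\le r_0$, in which case $[\gamma\xi]=[\gamma v]$, or $[\gamma\xi]\ge r_0M(\gamma)^{-2}$. For small $\alpha$ we obtain
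$$\mathbb E\big([\gamma_\ell\xi]^{-\alpha}\big)\le e^{-\alpha(1-\varepsilon)\ell}[\xi]^{-\alpha}+C.$$
Iterating proves (b). ∎

**Theorem 4.** *For $0<\varepsilon<1$ there is $C$ such that if $t\in(0,\frac12)$, $n\ge C\log(1/t)$ and $F_n(\xi)\ge t$, then $q\xi\in U_{(1-\varepsilon)n}$ for some $q\le t^{-C}$.*

This implies Theorem A. Indeed, define $\varphi_a:\mathbb T^d\to X$ by $\varphi_a(v)(y)=\langle a,yv\rangle$. This homomorphism is $\Gamma$-equivariant, and
$$|\varphi_a(v)|=|v|_a,\qquad F_n(\varphi_a(v))=|\mathbb E\,e(\langle a,\gamma_nv\rangle)|.$$

**Lemma 5.** *Theorem 4 follows from this statement:*

**(W)** *For every $\eta>0$ there is $\delta>0$ such that, for large $n$, $F_n(\xi)\ge e^{-\delta n}$ implies $|q\xi|\le e^{-\lambda_*n/2}$ for some $q\le e^{\eta n}$.*

*Proof.* There is $c>0$ such that $|\zeta|\le e^{-\lambda_*m/2}$ implies $[\zeta]\le e^{-cm}$ for large $m$. Take $\alpha$ from Lemma 3(b) with $\varepsilon/2$. Put $\eta=\alpha c/4$ and take $\delta\le\eta$ from (W). Let $m=\lceil C'\log(1/t)\rceil$, with $C'$ so large that $m$ is large and $t/2\ge e^{-\delta m}$.

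By (1), $F_m(\gamma_{n-m}\xi)\ge t/2$ with probability at least $t/2$. So for some fixed $q\le e^{\eta m}$, we have $[\gamma_{n-m}q\xi]\le e^{-cm}$ with probability at least $e^{-2\eta m}$. If $q\xi\ne0$, Lemma 3(b) gives
$$e^{\alpha cm/2}\le Ce^{-\alpha(1-\varepsilon/2)(n-m)}[q\xi]^{-\alpha}+C.$$
The left side exceeds $2C$. Hence $[q\xi]\le e^{-(1-\varepsilon/2)(n-m)}\le e^{-(1-\varepsilon)n}$ once $n\ge2m/\varepsilon$. ∎

## 4. Setting up the induction

We prove Theorem 4 by induction on the rank of $R$.

**The case $N=0$.** Here $G$ is reductive and perfect, hence semisimple. The algebra $J_{\mathbb Q}$ has an identity $\iota$, and $k\iota\in J$ for some integer $k\ge1$. Write $\xi=k\xi'$. Then
$$\xi(\gamma-1)=(\gamma\xi')(k\iota)-\xi'(k\iota).$$
So $F_n(\xi)$ is the modulus of the Fourier coefficient of $\gamma_n\xi'$ at the fixed frequency $k\iota$. The orbit of this frequency spans $J_{\mathbb R}$, and all simple submodules of $V$ have exponent at least $\lambda_*$. Thus (T1), applied on $X$, gives (W).

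**The case $N\ne0$.** Choose a minimal nonzero two-sided ideal $I_{\mathbb Q}\subset N$ of $R_{\mathbb Q}$, and put $I=I_{\mathbb Q}\cap J$. By minimality and nilpotence, $NI=IN=0$. In particular $I^2=0$.

The group $\Gamma$ acts by left multiplication on the lattice $\bar R=R/(R\cap I_{\mathbb Q})$. The image of $\mu_0$ satisfies (P), with the same simple modules and exponents. Its ring is $\bar R$. We put bars on the objects attached to it, so
$$\bar J=J/I,\qquad\bar X=\{\xi\in X:\xi|_I=0\},\qquad\bar F_n=F_n|_{\bar X}.$$
Since $\mathcal A_\beta$ maps onto $\bar{\mathcal A}_\beta$, we have $\bar U_n\subset O(1)U_n$, and $B_n$ maps into $O(1)\bar B_n$.

By induction, for every $\varepsilon>0$ there is $\delta>0$ such that the following hold for large $n$.

**(H1)** If $\xi\in\bar X$ and $F_n(\xi)\ge e^{-\delta n}$, then $q\xi\in e^{\varepsilon n}\bar U_n$ for some $q\le e^{\varepsilon n}$.

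**(H2)** In each coset of $\bar X$, the set $\{F_n\ge e^{-\delta n}\}$ has relative measure at most $e^{-(\bar\kappa-\varepsilon)n}$, and is covered by $e^{\varepsilon n}$ balls of radius $e^{-\lambda_*n}$.

For (H2), Lemma 2(b) covers the part of $\{F_n\ge t\}$ in a coset by $2/t^2$ translates of $\bar X\cap\{F_n\ge t^2/2\}$. Now use (H1) with a smaller $\varepsilon$.

Let $Y_{m,s}=\sum_{i=1}^s(h_i-h_i')\in J$, where the $2s$ matrices are independent with law $P_m$. Its Fourier transform is $F_m^{2s}$. By Fourier inversion on $\bar X$ and (H2), we obtain:

**(H3)** For every $\varepsilon>0$ and all large $s$ and $m$, the image of $Y_{m,s}$ in $\bar J$ takes each value with probability at most $e^{-(\bar\kappa-\varepsilon)m}$.

Transposing all matrices preserves (P), the functions $F_n$ and the ideals $\mathcal A_\beta$, and exchanges left and right. We will use this symmetry twice.

Call $I$ *degenerate* if $IJ=0$ or $JI=0$. The sets $\{w\in I_{\mathbb Q}:wJ=0\}$ and $\{w\in I_{\mathbb Q}:Jw=0\}$ are two-sided ideals. So if $I$ is nondegenerate,
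$$wJ\ne0\quad\text{and}\quad Jw\ne0\qquad\text{for all }w\in I\setminus\{0\}.\tag{3}$$

## 5. A sum-product argument

By (H2), the set where $F_n$ is large has volume at most about $e^{-\bar\kappa n}$. We now gain an exponential factor. Step 4 below is modelled on the ratio-set argument for the sum-product theorem in prime fields; see [BGK].

**Proposition 6.** *If $I$ is nondegenerate, there is $c_1>0$ such that $\operatorname{vol}\{F_n>e^{-c_1n}\}\le e^{-(\bar\kappa+c_1)n}$ for large $n$.*

*Proof.* Suppose not. Then along a sequence $n\to\infty$ there is $t=e^{-o(n)}$ such that the open set $S=\{F_n>t\}$ has volume at least $e^{-\bar\kappa n-o(n)}$. For $0\le k\le n/2$ put $S_k=\{F_{n-k}\ge t^2/2\}$. By (H2),
$$\operatorname{vol}S_k\le e^{-\bar\kappa(n-k)+o(n)}.$$
Let $\xi,\xi'$ be uniform in a nonempty open subset of $S$, and let $h,h'$ have law $P_k$, all independent. By (1) and Lemma 2(a), $\mathbb EF_{n-k}(h\xi-h'\xi')\ge t^2$. Therefore
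$$\mathbb P(h\xi-h'\xi'\in S_k)\ge t^2/2.\tag{4}$$

**Step 1: an approximate group that many elements nearly preserve.** By (4) with $k=0$ and Cauchy–Schwarz,
$$\|1_S*1_{-S}\|_2^2\ge\frac{t^4\operatorname{vol}(S)^4}{4\operatorname{vol}S_0}\ge e^{-o(n)}\operatorname{vol}(S)^3.$$
Take $H$ and $K=e^{o(n)}$ from (T4), and let $A$ be the large intersection of $S$ with a translate of $H$. Both $A$ and $H$ have volume $e^{-\bar\kappa n+o(n)}$.

For $b\in R$, let $\mathcal N(b)$ be the least number of translates of $H$ that cover $bH$. Then
$$\mathcal N(bb')\le\mathcal N(b)\mathcal N(b'),\qquad\mathcal N(b\pm b')\le K\mathcal N(b)\mathcal N(b').\tag{5}$$

Apply (4) with $\xi,\xi'$ uniform in $A$. There are $h_k\in\Gamma$ and $E_k\subset\Gamma$, with $P_k(E_k)\ge t^2/4$, such that $\mathbb P(h\xi-h_k\xi'\in S_k)\ge t^2/4$ for each $h\in E_k$. For such $h$, some translate of $h_kA$ meets $hA$ in volume at least
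$$\frac{t^2\operatorname{vol}(A)^2}{4\operatorname{vol}S_k}\ge e^{-\bar\kappa k-o(n)}\operatorname{vol}H.$$
Put $b=h_k^{-1}h$. Then $bH$ meets a translate of $H$ in a set $Z$ of at least this volume. We have $\operatorname{vol}(bH+Z)\le\operatorname{vol}(b(H+H))\le K\operatorname{vol}H$. By Ruzsa's covering lemma, $K\operatorname{vol}H/\operatorname{vol}Z$ translates of $Z-Z\subset H+H$ cover $bH$. Thus
$$\mathcal N(h_k^{-1}h)\le e^{\bar\kappa k+o(n)}\qquad(h\in E_k).\tag{6}$$

**Step 2: nonzero elements of $I$ are far from preserving $H$.** We show that, uniformly in $w$,
$$\mathcal N(w)\ge e^{2c_0n-o(n)}\qquad(w\in I\setminus\{0\}).\tag{7}$$
By (3), $T=wX$ is a nontrivial subtorus. Since $Jw\subset I$, the map $w:X\to T$ factors through $X/\bar X$. By (H2), the image of $A$ in $X/\bar X$ has measure at least $e^{-o(n)}$. So $wA$ has measure at least $e^{-o(n)}$ in $T$. Consequently $A+wA$ has relative measure at least $e^{-o(n)}$ in every coset of $T$ that meets $A$.

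On the other hand, let $\gamma_n'$ be an independent copy of $\gamma_n$. The mean of $F_n^2$ on any coset of $T$ is at most $\mathbb P(\gamma_n-\gamma_n'\in T^\perp)$, which is at most $e^{-2c_0n}$ by Lemma 1(a). So $A$ has relative measure at most $t^{-2}e^{-2c_0n}$ in every coset. Comparing the two bounds,
$$e^{2c_0n-o(n)}\operatorname{vol}A\le\operatorname{vol}(A+wA)\le\operatorname{vol}(H+wH)\le K\mathcal N(w)\operatorname{vol}H.$$
This proves (7).

**Step 3: two sets of ring elements.** Fix, in this order, a small $\varepsilon>0$, an $s$ given by (H3), and small $\eta,\eta'>0$. Put $m=\lfloor\eta n\rfloor$, $m'=\lfloor\eta'm\rfloor$ and $M=e^{\varepsilon m}$. Let $E=\{h\in E_m:h-1\in MB_m\}$. By Lemma 3(a), $P_m(E)\ge e^{-o(n)}$.

Let $\Sigma_0$ be the set of sums of $s$ differences of elements of $E$. Define subsets of $J$ by
$$\Sigma=h_m^{-1}(\Sigma_0-\Sigma_0),\qquad\Sigma'=h_{m'}^{-1}(E_{m'}-E_{m'}).$$
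They have two properties.

**(α)** No nonzero element of $I$ is a signed sum of at most $D+3$ products $bb'$ with $b,b'\in\Sigma\cup\Sigma'\cup\{1\}$.

Indeed, by (5) and (6), such a sum has $\mathcal N\le e^{O(sm)+o(n)}$. For small $\eta$ this is less than the bound (7).

**(β)** Given $w\in I\setminus\{0\}$ and integers $k_1,\dots,k_D$ with $|k_i|\le M$, there are $v,u_1,\dots,u_D\in\Sigma$ with $u_i-k_iv\in I$ and $wv\ne0$.

To prove this, note that $\mathbb P(Y_{m,s}\in\Sigma_0)\ge e^{-o(n)}$. By (H3), the image $\bar\Sigma_0\subset\bar J$ has at least $e^{(\bar\kappa-2\varepsilon)m}$ elements. It lies in $O(sM)\bar B_m$. Consider the map
$$\bar\Sigma_0^{\,D+1}\to\big(\bar J\cap O(sM^2)\bar B_m\big)^D,\qquad(z,z_1,\dots,z_D)\mapsto(z_i-k_iz)_i.$$
It has a fibre of size at least $e^{(\bar\kappa-O(\varepsilon))m}$. On this fibre, $z$ determines the other coordinates.

An affine hyperplane contains at most $e^{(\bar\kappa-\lambda_*+O(\varepsilon))m}$ points of $\bar\Sigma_0$. To see this, translate these points by the first $e^{\lambda_*m}$ multiples of a basis vector of $\bar J$ transverse to the hyperplane. The translates are disjoint and stay in $O(sM)\bar B_m$.

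By (3) and $I^2=0$, the equation $wh_m^{-1}y=0$ defines a proper subspace of $\bar J_{\mathbb Q}$. So for small $\varepsilon$, the fibre contains two points with $wh_m^{-1}(z-z')\ne0$. Lift them to $\Sigma_0^{D+1}$, subtract, and multiply on the left by $h_m^{-1}$. This proves (β).

**Step 4: integer relations lift exactly.** We claim that for every integer $k$ with $|k|\le M$,
$$u,v\in\Sigma,\quad u-kv\in I\quad\Longrightarrow\quad u=kv.\tag{8}$$
Since $\Sigma=-\Sigma$, it suffices to treat $k\ge0$. The case $k=0$ follows from (α).

Assume (8) for some $k\le M-1$. Suppose that $u,v\in\Sigma$ and that $w=u-(k+1)v$ is a nonzero element of $I$. By (β), there are $u',v'\in\Sigma$ with $u'-kv'\in I$ and $wv'\ne0$. By induction $u'=kv'$. Then
$$uv'-vu'-vv'=wv'\in I\setminus\{0\},$$
contradicting (α). This proves (8).

**Step 5: the contradiction.** Apply Lemma 1(b) to $E_{m'}$. By Cramer's rule, a nonzero multiple of a fixed element of $I\setminus\{0\}$ is an integer combination of $D$ differences of elements of $E_{m'}$, with coefficients $e^{O(m')}$. For small $\eta'$ these coefficients are at most $M$. Multiplying by $h_{m'}^{-1}$ gives
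$$w=\sum_{i=1}^Dk_ib_i\in I\setminus\{0\},\qquad b_i\in\Sigma',\quad|k_i|\le M.$$
Take $v,u_i$ from (β). By (8), $u_i=k_iv$. So $\sum b_iu_i=wv\in I\setminus\{0\}$, contradicting (α). ∎

## 6. Completing the induction

Write $X[q]$ for the $q$-torsion subgroup of $X$.

**Proposition 7.** *Suppose that $I$ is nondegenerate. For every $\varepsilon>0$ there is $\delta>0$ such that, for large $n$, every $\xi$ with $F_n(\xi)\ge e^{-\delta n}$ lies in $\bar X+X[q]+e^{\varepsilon n}U_n$ for some $q\le e^{\varepsilon n}$.*

*Proof.* Fix $\varepsilon_1>0$ with $(D+3)\varepsilon_1<\frac12\min(c_1,\lambda_*)$. Fix $s$ so large that (H3) holds with $\varepsilon_1$, and that, by Proposition 6,
$$\max_y\mathbb P(Y_{m,s}=y)\le\int_XF_m^{2s}\le2e^{-(\bar\kappa+c_1)m}\tag{9}$$
for large $m$. Take $\eta$ small in terms of $\varepsilon$, and then $\delta$ small in terms of all these parameters. Put $m=\lfloor\eta n\rfloor$, $t=e^{-\delta n}$ and $\tau=t^{4s}/2$.

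For $y\in R$ define $\psi(y)=\mathbb EF_{n-2m}(yh\xi)^2$, where $h$ has law $P_m$. Then $\psi(y)=\mathbb E\chi(y)$ for the random character $\chi(y)=e(\xi((\gamma-\gamma')yh))$, where $\gamma,\gamma'$ have law $P_{n-2m}$ and all three matrices are independent. By (1), $\mathbb E\psi(\gamma_m)\ge t^2$. Hence
$$\mathbb E\psi(Y_{m,s})=\mathbb E_\chi|\mathbb E\chi(\gamma_m)|^{2s}\ge t^{4s}=2\tau.$$

Let $\Phi=\{y\in J\cap2se^{\varepsilon_1m}B_m:\psi(y)\ge\tau\}$. By Lemma 3(a), $\mathbb P(Y_{m,s}\in\Phi)\ge\tau/2$. So (9) and (H3) give
$$\#\Phi\ge e^{(\bar\kappa+c_1-\varepsilon_1)m},\qquad\#\bar\Phi\ge e^{(\bar\kappa-2\varepsilon_1)m}.$$
The image $\bar\Phi$ lies in a bounded dilate of $e^{\varepsilon_1m}\bar B_m$. Any such dilate contains at most $e^{(\bar\kappa+(D+1)\varepsilon_1)m}$ points of $\bar J$ for large $m$.

**Generating the radical.** Put
$$\Psi=\{y\in(\Phi-\Phi)\cap N:\psi(y)\ge\tau^2/2\}.$$
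Some coset of $I$ contains at least $e^{c_1m/2}>2/\tau^2$ points of $\Phi$. By Lemma 2(b), $\Psi$ contains a nonzero element of $I$. So the two-sided ideal $N'$ of $R_{\mathbb Q}$ generated by $\Psi$ contains $I_{\mathbb Q}$.

Suppose that $N'\ne N$. Choose $z\notin N'$ from a fixed basis of $N\cap J$. The points $\bar y+j\bar z$, with $\bar y\in\bar\Phi$ and $0\le j\le e^{\lambda_*m}$, lie in a bounded dilate of $e^{\varepsilon_1m}\bar B_m$. One of them has at least $e^{\lambda_*m/2}>2/\tau^2$ representations. The corresponding elements of $\Phi$ are congruent modulo $N$ and distinct modulo $N'$. Lemma 2(b) gives an element of $\Psi\setminus N'$, a contradiction. Thus $N'=N$.

For $y\in\Psi$, the set of $h$ with $F_{n-2m}(yh\xi)\ge\tau/2$ has $P_m$-measure at least $\tau^2/4$. By Lemma 1(b), it contains matrices of norm $e^{O(m)}$ that span $R_{\mathbb Q}$. The resulting products $yh$ generate $N$ as a left ideal. We therefore obtain at most $D$ elements $b_i\in N\cap J$ with
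$$\sum_iR_{\mathbb Q}b_i=N,\qquad\|b_i\|\le e^{O(m)},\qquad F_{n-2m}(b_i\xi)\ge\tau/2.$$

**Using the induction hypothesis.** Since $IN=0$, each $b_i\xi$ lies in $\bar X$. By (H1), $q_ib_i\xi\in e^{O(\eta n)}U_n$ for some $q_i\le e^{\eta n}$.

Let $z$ run over the fixed basis of $N\cap J$. By Cramer's rule, there is a positive integer $q_0\le e^{O(m)}$ such that each $q_0z$ has the form $\sum r_ib_i$, with $r_i\in R$ of norm $e^{O(m)}$. Hence there is $q\le e^{O(\eta n)}$ for which each character $y\mapsto q\xi(yz)$ of $J$ has a lift in $e^{O(\eta n)}U_n$. By transposition, after enlarging $q$, the same holds for each $y\mapsto q\xi(zy)$.

By (2), the products $y_iz$ and $zy_i$ span $N$. After multiplying $q$ by a fixed integer, $q\xi|_{N\cap J}$ therefore has a lift $v\in N_{\mathbb R}^*$ of norm at most $e^{-\lambda_*n+O(\eta n)}$. Small lifts are unique, so the forms $y\mapsto v(yz)$ and $y\mapsto v(zy)$ are the lifts found above.

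Thus $v$ has norm at most $e^{-\beta n+O(\eta n)}$ on $\mathcal A_\beta N_{\mathbb R}+N_{\mathbb R}\mathcal A_\beta$, for every $\beta$. Extend $v$ to $J_{\mathbb R}$ by zero on $\mathcal S\iota_{\lambda_*}$. By (2), the extension lies in $e^{O(\eta n)}U_n$.

Finally, $q(\xi-v/q)$ vanishes on $I$, which is a direct summand of $J$. So $\xi-v/q\in\bar X+X[q]$. ∎

**End of the proof of Theorem 4.** Let $\varepsilon>0$ be small. We claim that for some $\delta\in(0,\varepsilon)$, all large $n$ and all $\xi$,
$$\Gamma\xi\cap\{F_n\ge e^{-\delta n}\}\text{ is covered by }e^{O(\varepsilon n)}\text{ balls of radius }O(e^{-\lambda_*n}).\tag{10}$$

If $I$ is degenerate, we may assume by transposition that $IJ=0$. Then $\Gamma\xi\subset\xi+\bar X$, and (10) follows from (H2).

If $I$ is nondegenerate, Proposition 7 covers $\{F_n\ge e^{-\delta n}\}$ by $e^{O(\varepsilon n)}$ translates of $\bar X+e^{-2\varepsilon n}U_n$. By Lemma 3(a), translation by an element of $e^{-2\varepsilon n}U_n$ changes $F_n$ by $O(e^{-\varepsilon n}+e^{-cn})$. For small $\delta$ this is less than $e^{-\delta n}/2$. So (10) again follows from (H2).

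Now put $m=\lceil C_1\varepsilon n\rceil$, where $C_1$ is a large constant independent of $\varepsilon$. Suppose that $F_n(\xi)\ge e^{-\delta n/4}$. By (1), and (10) at time $n-m$, some ball of radius $O(e^{-\lambda_*(n-m)})$ contains $\gamma_m\xi$ with probability at least $e^{-O(\varepsilon n)}\ge e^{-c_0m}$. Lemma 1(c) gives $q\le e^{O(\varepsilon n)}$ with $|q\xi|\le e^{-\lambda_*n+O(\varepsilon n)}$. Since $\varepsilon$ is arbitrarily small, (W) holds. This proves Theorems 4 and A. ∎

## 7. Concentration of affine walks

The next proposition replaces the initial non-concentration estimate of [HLL1], whose proof relies on finite support. As in [LV], we follow the decay of an $L^2$-norm along the walk.

**Proposition 8.** *Suppose that $G^\circ$ is perfect and fixes no nonzero vector of $\mathbb R^d$. There is $C=C(\mu_0)$ with the following property. Let $\tau\in(0,\frac12)$, $k\ge C\log(1/\tau)$ and $\rho>0$. Suppose that some ball of radius $\rho$ contains $x_k$ with probability at least $\tau$. Then there are $q\le\tau^{-C}$, $j\le k$, and $z$ in the support of the law of $x_j$, such that*
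$$\mu\{g:|q(gz-z)|>e^{Ck}\rho\}\le\frac{C\log(1/\tau)}k,\qquad\mathbb P(|x_j-z|\le e^{Ck}\rho)\ge\tau^C.$$

*Proof.* Fix a small $\delta=\delta(\mu_0)>0$. We choose $C$ last. Put $\alpha=\log(1/\tau)/k\le1/C$. We may assume that $\rho\le e^{-Ck}$, since otherwise $q=1$, $j=0$, $z=x$ work.

Call a distance *tiny* if it is at most $e^{O_\delta(k)}\rho$. Write $\pi\approx\pi'$ if the probability measures $\pi,\pi'$ have a coupling in which the distance is tiny outside an event of probability $O(\delta)$. This last implied constant does not depend on $\delta$.

**Step 1: an almost invariant norm.** Let $r\ge\rho$ be a random radius with $\mathbb P(r\ge s)=(\rho/s)^\alpha$ for $s\ge\rho$. Let $Q_r$ be the image of $[0,r]^d$ in $\mathbb T^d$. For a signed measure $\nu$, put
$$\|\nu\|^2=\mathbb E_r\int\frac{\nu(y+Q_r)^2}{\operatorname{vol}Q_r}\,dy=\iint K(z-z')\,d\nu(z)\,d\nu(z'),$$
where $K(v)=\mathbb E_r[\operatorname{vol}(Q_r\cap(Q_r+v))/\operatorname{vol}Q_r]$.

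The ratio in this expectation lies between $(1-d|v|/r)_+$ and $1_{|v|\le r}$. Integrating in $r$ gives
$$\frac{d^{-\alpha}}{1+\alpha}K_0(v)\le K(v)\le K_0(v),\qquad K_0(v)=\min\{1,(\rho/|v|)^\alpha\}.$$
So, with $M(\gamma)=3d\max(\|\gamma\|,\|\gamma^{-1}\|)$ in the sup operator norm,
$$M(\gamma)^{-\alpha}K(v)\le K(\gamma v)\le M(\gamma)^\alpha K(v).\tag{11}$$
By the exponential moment and Jensen's inequality, $\int M^\alpha d\mu_0\le e^{C_2\alpha}$ for some $C_2=C_2(\mu_0)$.

Let $\nu_j$ be the law of $x_j$, and put $b_j=e^{-C_2\alpha j}\|\nu_j\|^2$. Since $\nu_{j+1}=\int g\nu_j\,d\mu(g)$, we have
$$\int\|g\nu_j-\nu_{j+1}\|^2d\mu(g)=\int\|g\nu_j\|^2d\mu(g)-\|\nu_{j+1}\|^2\le\Big(\frac{b_j}{b_{j+1}}-1\Big)\|\nu_{j+1}\|^2.\tag{12}$$
Thus $b_j$ decreases from $b_0=1$. The hypothesis gives $\|\nu_k\|^2\ge\tau^2/2$. Hence $\|\nu_j\|^2\ge b_k\ge\tau_1:=\tau^{C_2+3}$ for all $j\le k$.

Since $\sum_{j<k}\log(b_j/b_{j+1})=O(\alpha k)$, there is an interval $\mathcal I\subset[0,k)$ of $\lceil1/\delta\rceil$ integers on which $b_j/b_{j+1}=1+O_\delta(\alpha)$. Call $g$, with linear part $\gamma$, *good* if
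$$M(\gamma)^\alpha\le1+\delta\qquad\text{and}\qquad\|g\nu_j-\nu_{j+1}\|\le\delta\|\nu_{j+1}\|\quad\text{for all }j\in\mathcal I.$$
By (12) and Markov's inequality,
$$\mu\{g\text{ is not good}\}=O_\delta(\alpha).\tag{13}$$
Good elements satisfy $M(\gamma)\le e^k$.

**Step 2: an almost invariant measure with small support.** For a probability measure $\nu$, put $\nu^\sharp=(K*\nu)\,\nu/\|\nu\|^2$. To sample from it, choose $(r,y)$ with density $\nu(y+Q_r)^2/\|\nu\|^2$ with respect to $d\mathbb P(r)\,dy/\operatorname{vol}Q_r$. Then choose a point from $\nu$ conditioned on $y+Q_r$.

Take $r_0=e^{C_3k}\rho$, with $C_3=O_\delta(1)$ so large that $\mathbb P(r>r_0)=\tau^{C_3}\le\delta\tau_1$. Let $g$ be good and $j\in\mathcal I$. By Cauchy–Schwarz, the densities of $(r,y)$ for $g\nu_j$ and $\nu_{j+1}$ differ by $O(\delta)$ in $L^1$. Under the second density, $r>r_0$ has probability at most $\delta$. Therefore $(g\nu_j)^\sharp\approx\nu_{j+1}^\sharp$. By (11), $(g\nu_j)^\sharp$ and $g(\nu_j^\sharp)$ differ by $O(\delta)$ in total variation. So the average $\pi_0$ of $\nu_j^\sharp$ over $j\in\mathcal I$ satisfies $g\pi_0\approx\pi_0$.

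Call $z\in\operatorname{supp}\nu_j$ *heavy* for $j$ if $\nu_j(B(z,r_0))\ge\delta\tau_1$. At the other points, $K*\nu_j\le2\delta\tau_1$, so they have $\nu_j^\sharp$-measure at most $2\delta$. A maximal $2r_0$-separated set of heavy points has at most $1/(\delta\tau_1)$ elements. Moving mass to these sets, we obtain a probability measure $\pi\approx\pi_0$ on a set $Z$ of heavy points, with
$$\#Z\le\tau^{-O_\delta(1)},\qquad g\pi\approx\pi\quad\text{for all good }g.$$

**Step 3: most differences are nearly torsion.** Let $\omega$ be the law of $z'-z$, where $z,z'$ are independent with law $\pi$. Then $\gamma\omega\approx\omega$ whenever $\gamma$ is the linear part of a good element.

Fix, independently of $\delta$, a finite symmetric set $S\subset\Gamma\cap G^\circ$ generating a Zariski-dense subgroup of $G^\circ$. It exists by the first paragraph of the proof of Lemma 1. Its elements are words in finitely many elements of $\operatorname{supp}\mu_0$ and their inverses. By (13), each of those finitely many elements is the linear part of a good element when $C$ is large. Hence $s\omega\approx\omega$ for all $s\in S$.

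For $s\in S$, choose a coupling $p_s(v,v')$ of $\omega$ with itself witnessing this. Let $\Theta_s(v,v')=p_s(v,v')/\omega(v)$ if $|sv-v'|$ is tiny, and $0$ otherwise. Both $\Theta_s$ and its adjoint on $\ell^2(\omega)$ are substochastic. Thus
$$\Theta=\frac1{2\#S}\sum_{s\in S}(\Theta_s+\Theta_s^*)$$
is a self-adjoint contraction with $\langle\Theta\mathbf 1,\mathbf 1\rangle\ge1-O(\delta)$.

For $m\le k$, the entry $\Theta^{2m}(v,v)$ is at most the probability that a random word of length $2m$ in $S$ moves $v$ a tiny distance. Let $c_0$ be the constant of Lemma 1 for the uniform measure on $S$, and put
$$W=\{v\in\operatorname{supp}\omega:\Theta^{2m}(v,v)<e^{-2c_0m}\}.$$
Choose $m=O_\delta(\log(1/\tau))$ large enough for Lemma 1, and with $(\#Z)^2e^{-c_0m}\le\delta$. By Lemma 1(c), each $v\in\operatorname{supp}\omega\setminus W$ is at a tiny distance from a torsion point of order at most $Q=e^{O(m)}$.

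Let $\Pi$ be the spectral projection of $\Theta$ onto $[e^{-c_0/2},1]$. Then $\|\mathbf 1-\Pi\mathbf 1\|^2=O(\delta)$. Also $\Pi\le e^{c_0m}\Theta^{2m}$ as operators, so
$$\|1_W\Pi\|_{\mathrm{op}}^2\le\operatorname{tr}(1_W\Pi1_W)\le(\#Z)^2e^{-c_0m}\le\delta.$$
Hence $\omega(W)^{1/2}\le\|\mathbf 1-\Pi\mathbf 1\|+\|1_W\Pi\|_{\mathrm{op}}=O(\delta^{1/2})$.

Take $\delta$ so small that $\omega(W)$, and the failure probability in $g\pi\approx\pi$, are at most $1/100$. There is then $z\in Z$ such that, for $\pi$-proportion at least $0.99$ of the points $z'$, the difference $z'-z$ is at a tiny distance from a torsion point $w(z')$ of order at most $Q$.

**Step 4: a common denominator.** Let $g$ be good, with linear part $\gamma$. Take a coupling $(z',z'')$ of $\pi$ with itself witnessing $g\pi\approx\pi$. With probability at least $0.97$, both $w(z')$ and $w(z'')$ are defined and $|gz'-z''|$ is tiny. On this event, $gz-z$ is at a tiny distance from $w(z'')-\gamma w(z')$.

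This last point has order at most $Q^2$. Distinct points of such orders are at least $Q^{-4}$ apart. Since $\rho\le e^{-Ck}$ with $C$ large, it is the same point $u_g$ throughout the event.

A prime power dividing $\operatorname{ord}u_g$ divides $\operatorname{ord}w(z')$ or $\operatorname{ord}w(z'')$ on this event. So it divides $\operatorname{ord}w(\cdot)$ on a set of $\pi$-measure at least $1/3$. Let $q$ be the least common multiple of all prime powers with this last property. Then
$$\log q=\sum_{p^i\mid q}\log p\le3\sum_{p^i}\pi\{p^i\mid\operatorname{ord}w\}\log p=3\int\log\operatorname{ord}w\,d\pi\le3\log Q,$$
where the integral is over the domain of $w$.

Thus $q\le\tau^{-O_\delta(1)}$, and $qu_g=0$ for every good $g$. So $|q(gz-z)|$ is tiny for all good $g$. Together with (13) and the heaviness of $z$, this proves the proposition. ∎

## 8. Proofs of the affine statements

**Proof of Theorem B.** In case (P), let $\varphi=\varphi_a:\mathbb T^d\to X$. In case (S), let $\varphi$ be the identity of $\mathbb T^d$. In that case $G$ is semisimple [BQ1, Lemme 8.5] and $G^\circ$ acts irreducibly. In both cases $|\varphi(v)|=|v|_a$, and $\varphi(x_n)$ is an affine walk. The law of its linear part depends only on $\mu_0$ and satisfies the hypotheses of Proposition 8.

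Fix $\lambda<\lambda'<\lambda_*$, and put $k=\lfloor\varepsilon'n\rfloor$ with $\varepsilon'\le\varepsilon$ small. Let $x_k'$ be an independent copy of $x_k$, and let $\gamma_{n-k}$ be independent of both. Conditioning on the last $n-k$ steps and applying Cauchy–Schwarz removes their translation part:
$$t^2\le\mathbb E\,e(\langle a,\gamma_{n-k}(x_k-x_k')\rangle).$$
So with probability at least $t^2/2$, the linear walk started at $x_k-x_k'$ has a coefficient of modulus at least $t^2/2$ at frequency $a$ and time $n-k$.

Apply Theorem 4 in case (P), and (T1) in case (S). On this event, $\varphi(x_k)-\varphi(x_k')$ is within $\rho=e^{-\lambda'(n-k)}$ of one of $e^{O_{\lambda'}(L)}$ torsion points. Fixing $x_k'$ and the torsion point, we find a ball of radius $\rho$ that contains $\varphi(x_k)$ with probability at least $\tau=e^{-O_{\lambda'}(L)}$.

Now apply Proposition 8, and call its constant $C_0$. For small $\varepsilon'$ we have $e^{C_0k}\rho\le e^{-\lambda n}$. The point it provides lies in $\varphi(\mathbb T^d)$, and any preimage $z$ satisfies (i) and (ii). ∎

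**Proof of Corollary C.** Apply Theorem B with $\lambda'\in(\lambda,\lambda_*)$ and small $\varepsilon$. When $n/L$ is large, the bound in (i) is less than the smallest atom of the probability space. So $|q(gz-z)|_a\le e^{-\lambda'n}$ for all $g\in\operatorname{supp}\mu$.

There is $M\ge2$, independent of $a$ and $u$, with $|\gamma^{\pm1}v|_a\le M|v|_a$ for $\gamma\in\operatorname{supp}\mu_0$. By (ii), some product $h$ of $j\le\varepsilon n$ elements of $\operatorname{supp}\mu$ satisfies $|hx-z|_a\le e^{-\lambda'n}$. Induction on $j$ gives $|q(hz-z)|_a\le M^je^{-\lambda'n}$. Hence
$$|q(x-z)|_a\le M^j(q+M^j)e^{-\lambda'n}.$$
The identity $gx-x=(gz-z)+(\gamma-1)(x-z)$ finishes the proof, for small $\varepsilon$ and large $n/L$. ∎

**Proof of Corollary D.** Suppose that the walk does not equidistribute. Then some $a\ne0$ and $t\in(0,\frac12)$ satisfy the hypothesis of Theorem B for infinitely many $n$. Apply the theorem with small $\varepsilon$. Pass to a subsequence along which $q$ is constant and the points $z_n$ converge to some $z$. By (i) and Fatou's lemma, $gz-z\in T_{a,q}$ for almost every $g$, and hence for all $g\in\operatorname{supp}\mu$.

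Choose a finite set $\Sigma\subset\operatorname{supp}\mu_0$ with no common nonzero fixed vector in the Lie algebra of the target of $\varphi$. For large $n$, each $\gamma\in\Sigma$ is the linear part of some $g\in\operatorname{supp}\mu$ outside the exceptional set in (i). This gives $|q(\gamma-1)(z_n-z)|_a\le e^{-\lambda n}$. Therefore $|q'(z_n-z)|_a=O(e^{-\lambda n})$ for a fixed multiple $q'$ of $q$.

By (ii) and Markov's inequality, some product $h$ of elements of $\operatorname{supp}\mu$ has linear part of norm $e^{O(\varepsilon n)}$ and satisfies $|hx-z_n|_a\le e^{-\lambda n}$. Since $hz-z\in T_{a,q}$, we obtain
$$|q'(x-z)|_a\le q'e^{O(\varepsilon n)-\lambda n}\longrightarrow0.$$
So $x+T_{a,q'}=z+T_{a,q'}$, and this coset is preserved by $\operatorname{supp}\mu$. The subgroup $T_{a,q'}$ is proper because $a$ is not invariant, and it is finite in case (S). ∎
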